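\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}

\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\fO}{\mathfrak O}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fW}{\mathfrak W}
\newcommand{\chB}{\check B}
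\newcommand{\chbfB}{\check{\mathbf B}}
\newcommand{\uG}{\underline G}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\QCA}{\mathrm{QCA}}

\title{The \v{C}ech-Loday anomaly classifies finite symmetries\\ of quantum spin systems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Kapustin and Xu defined the anomaly of a group action on a quantum spin system as a map to a \v{C}ech-Loday pro-homotopy type. They proved that it obstructs gauging, and computed the pro-type in one and two dimensions. We show that, once ancillas are allowed, the anomaly is a complete invariant of finite symmetries in every dimension. The stabilized pro-type on $\RR^d$ is essentially constant, and its homotopy groups are $U(1)$ and the classification groups of quantum cellular automata in dimensions less than $d$. For a finite group $G$, homotopy classes of maps from $BG$ to this type correspond bijectively to actions of $G$ by finite-depth circuits, taken up to conjugation and stacking with on-site actions. In particular, an action can be made on-site, and hence gauged, exactly when its stable anomaly vanishes. A similar classification holds for actions by arbitrary quantum cellular automata. Without stabilization, essential constancy fails on the uniform lattice $\ZZ^d$ for every $d\geq3$.
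\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We begin with the problem and the method in mathematical terms, and then turn to their meaning for lattice models.

Attach a matrix algebra to each point of a locally finite subset of $X=\RR^d$ and form the tensor product. A \emph{finite-depth circuit} is an automorphism composed of finitely many layers, each of which conjugates by unitaries with disjoint supports of uniformly bounded diameter. The simplest actions of a group $G$ by circuits are the \emph{on-site} actions, which are tensor products of unitary representations. We wish to classify all actions of $G$ by circuits, identifying conjugate actions and regarding on-site ones as trivial.

The circuits localized near the various cones in $X$ form a crossed precosheaf $\CE$. Kapustin and Xu \cite{KX} associate with each finite cover $\fU$ by cones a homotopy type $\chB_\CE(\fU|X)$, a nonabelian analog of the augmented \v{C}ech complex. An action of $G$ determines a map $BG\to\chB_\CE(\fU|X)$, its anomaly. They prove that the anomaly of a gaugeable action vanishes, and that a single cover suffices when $d\leq2$. They assert no converse to the first result, and they ask whether the second extends to $d\geq3$.

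The abelian case suggests how a converse could arise. Suppose that $G$ acts on a finite augmented complex
$$
\CF(X)\longleftarrow C_0\longleftarrow C_1\longleftarrow\cdots
$$
and that every $C_i$ is a coinduced module. By Shapiro's lemma, $H^1(G;\CF(X))$ is then equal to the corresponding hypercohomology group of the whole complex. In the nonabelian setting the former becomes a set of conjugacy classes of actions, and the latter a set of anomalies.

Cones do not give coinduced coefficients. Unions of well-separated cubes do, provided that each cube carries a copy of the regular representation which controls the gates near it. Our proof therefore has two steps. We cut the cones into large cubes without changing the \v{C}ech-Loday type, and then apply a Shapiro lemma for \v{C}ech-Loday complexes. The size of the cubes is sent to infinity while the depth of all circuits stays bounded. This supplies the uniformity needed to obtain a circuit of finite depth.

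In physics, the 't Hooft anomaly is expected to be the only obstruction to gauging. For spin chains this is a theorem: a finite symmetry with trivial Else-Nayak index \cite{EN} becomes on-site after adding ancillas and conjugating by a circuit \cite{SS,BDDC}. In higher dimensions there are additional lattice obstructions, with coefficients in the classification groups of quantum cellular automata (QCAs) \cite{KX25,KawS,SZJL,TLE}. These groups are mostly unknown, and our argument needs no information about them. It also gives a converse to theorems of Lieb-Schultz-Mattis type. A finite symmetry with trivial anomaly fixes, after ancillas are added, a state obtained from a product state by a finite-depth circuit.

\section{Summary of main results}\label{sec:summary}

Throughout, $X=\RR^d$ with $d\geq1$, and $[-,-]$ denotes free homotopy classes. We write $\CQ_\Sigma$, $\CC_\Sigma$ and $\CE_\Sigma$ for the crossed precosheaves of QCAs, of circuits, and of unitary-lifted circuits which \cite{KX} attaches to a spin system $\Sigma$. Their unions over all enlargements of $\Sigma$ by ancillas are denoted by $\CQ_\infty$, $\CC_\infty$ and $\CE_\infty$ (Section~\ref{sec:registers}).

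\medskip\noindent
\textbf{The stabilized pro-type.}
Let $\fO$ be the cover of $X$ by its $2^d$ closed orthants, and put
$$
\CB_d:=\chB_{\CE_\infty}(\fO|X).
$$
Let $\QCA_k$ be the group of $k$-dimensional QCAs modulo circuits and ancillas. For example, $\QCA_1\cong\QQ^\times_{>0}$ \cite{GNVW}.

\begin{theoremA}[Section~\ref{sec:protype}]
In every dimension the pro-type $\chbfB_{\CE_\infty}(X)$ is essentially constant, with value $\CB_d$. Its homotopy groups are
$$
\pi_k(\CB_d)\cong
\begin{cases}
\QCA_{d+1-k},&2\leq k\leq d,\\
U(1),&k=d+2,\\
0,&\text{otherwise.}
\end{cases}
$$
\end{theoremA}

\medskip\noindent
\textbf{Classification of finite symmetries.}
An action $\rho\colon G\to\CC_\infty(X)$ has a \emph{stable anomaly} $\alpha(\rho)\in[BG,\CB_d]$. Two actions $\rho_0,\rho_1$ are \emph{stably equivalent} if $\rho_0\otimes\sigma_0$ and $\rho_1\otimes\sigma_1$ are conjugate in $\CC_\infty(X)$ for some on-site actions $\sigma_0,\sigma_1$ on ancillas. For an integer $R\geq1$, let $\lambda_R$ be the on-site action with one copy of the regular representation at each point of $R(\ZZ+\frac12)^d$.

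\begin{theoremB}[Section~\ref{sec:classification}]
Let $G$ be finite. In every dimension, the stable anomaly is a bijection
$$
\{\text{actions of $G$ by finite-depth circuits}\}\big/\text{stable equivalence}
\ \xrightarrow{\ \cong\ }\ [BG,\CB_d].
$$
If $\alpha(\rho_0)=\alpha(\rho_1)$, then $\rho_0\otimes\lambda_R$ and $\rho_1\otimes\lambda_R$ are conjugate in $\CC_\infty(X)$ for all sufficiently large $R$.
\end{theoremB}

Thus, with ancillas, a finite symmetry is anomaly-free if and only if it can be gauged, if and only if it can be made on-site (Corollary~\ref{cor:converse}). This is a converse to Theorem~D of \cite{KX}. Theorem~\ref{thm:qca} extends the classification to actions by arbitrary QCAs.

Finiteness cannot be dropped. Every action of $\ZZ$ by circuits has trivial stable anomaly, because $\CB_d$ is simply connected. But the circuit which translates two copies of a lattice in opposite directions has powers of unbounded spread, so it is not stably equivalent to an on-site action.

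\medskip\noindent
\textbf{The role of ancillas.}
Besides the regular representations, the conjugating circuit in Theorem~B uses ancillas on which $G$ acts trivially. In low dimensions these can be omitted.

\begin{theoremC}[Section~\ref{sec:lowdim}]
Let $G$ be finite and $d\leq2$. If $\rho_0,\rho_1\colon G\to\CC_\Sigma(X)$ have the same $\CE_\Sigma$-anomaly, then for large $R$ the actions $\rho_0\otimes\lambda_R$ and $\rho_1\otimes\lambda_R$ are conjugate by a circuit which uses no further ancillas. For $d=2$, the stable equivalence classes of actions are in bijection with $H^2(G;\QQ^\times_{>0})\times H^4(G;U(1))$.
\end{theoremC}

In higher dimensions stabilization changes the answer. For a fixed spin system, the question of essential constancy raised at the end of \cite[\S11.3]{KX} has a negative answer.

\begin{theoremD}[Section~\ref{sec:uniform}]
Let $d\geq3$, and let $\Sigma$ have one spin of dimension $N\geq2$ at each point of $\ZZ^d$. For every finite cover $\fU$ of $X$, there is an action of the genus-four surface group by circuits whose $\CE_\Sigma$-anomaly is trivial at $\fU$ and nontrivial at a cover by two half-spaces. Hence $\chbfB_{\CE_\Sigma}(X)$ is not essentially constant.
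\end{theoremD}

As in \cite{JY,Lud}, ancillas are locally finite, but their density need not be bounded. For a finite group acting on a uniform lattice with $d\geq3$, we do not know whether ancillas of bounded density suffice in Theorem~B.

\subsection*{Relation to prior work}

The \v{C}ech-Loday formalism and its fibration theorem are taken from \cite{KX}. Theorem~A extends the computations in Theorems~F--H of that paper to all dimensions, and the suggestion that stabilization might be needed is made there.

For $d=1$, Theorem~B is due to Bols, De Roeck, De Wilde and Carvalho \cite{BDDC}, and the disentangling of anomaly-free actions also to Seifnashri and Shirley \cite{SS}. For $d=2$, Xue \cite{Xue} has shown that the two known indices are the only obstructions to gauging, so our results in that dimension overlap with that work. A homotopy-theoretic classification in all dimensions was conjectured by Tu, Long and Else \cite{TLE}. Czajka, Geiko and Thorngren \cite{CGT} and Ji and Yang \cite{JY,JY2} introduced other spaces of QCAs, also built from the groups $\QCA_k$, and showed that the resulting anomalies obstruct making an action on-site. Ji and Yang also prove a converse for projectively on-site actions. We know of no earlier proof of sufficiency for general actions when $d\geq3$. Corollary~\ref{cor:JY} shows that, in the unitary case on $\ZZ^d$, the obstruction of \cite{JY2} is complete as well.

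Several ingredients are borrowed. Regular representations are used to control a disentangling circuit in \cite{SS}, and the cohomology vanishing which they produce is analogous to that for actions with the Rokhlin property \cite{Izumi}. Lemma~\ref{lem:swindle} combines the swap construction of \cite{ANW} with the Eilenberg swindle, which is applied to QCAs in \cite{CGT,JY,Lud}. That a positive density of shifts should be an invariant when ancillas are uniform is suggested in \cite{KLH}; Theorem~D rests on a version of this for cones.

\subsection*{Reading guide}

Section~\ref{sec:general} proves two general results about crossed precosheaves and involves no physics. Section~\ref{sec:stable} introduces stabilization and proves Theorem~A. Section~\ref{sec:controlled} constructs the crossed precosheaf on which the classification rests, and Section~\ref{sec:finite} derives Theorems~B and~C from it. Section~\ref{sec:uniform} depends only on Sections~\ref{sec:recall} and~\ref{sec:registers}.

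\section{Comparison theorems for \v{C}ech-Loday complexes}\label{sec:general}

\subsection{The \v{C}ech-Loday complex}\label{sec:recall}

A crossed precosheaf on a meet-semilattice is a covariant functor $\CF$ to groups, together with pairings $h\colon\CF(U)\times\CF(V)\to\CF(U\wedge V)$ which obey the identities of commutators; see \cite[\S5.1]{KX}. An increasing family of subgroups with $[\CF(U),\CF(V)]\subseteq\CF(U\wedge V)$ is an example. If $U\leq W$, then $\CF(W)$ acts on $\CF(U)$ by ${}^\gamma a=h(\gamma,a)a$.

A \emph{configuration} $\xi=(U_1,\dots,U_n|W)$ consists of elements $U_i\leq W$. It determines a simplicial group $D(\xi)$ with $D(\xi)_0=\CF(W)$, whose classifying complex is $\chB_\CF(\xi)=\bar WD(\xi)$. We omit $\CF$ when it is understood, and use the following facts.

\begin{enumerate}
\item[(F1)] The complex $\chB_\CF(\xi)$ is connected and $(n+1)$-truncated. It is functorial in $\CF$ and, up to homotopy, in $\xi$. For $n=0$ it is $B\CF(W)$, which gives a natural map $\kappa\colon B\CF(W)\to\chB_\CF(\xi)$. The complexes of the finite covers of $X$ form a pro-object $\chbfB_\CF(X)$ \cite[Theorems~A and~C]{KX}. The anomaly of $\rho\colon G\to\CF(X)$ is $\kappa\circ B\rho$.

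\item[(F2)] For $V\leq W$ put $\xi|_V=(U_1\wedge V,\dots,U_n\wedge V|V)$. There is a homotopy fibration sequence
$$
\chB(\xi|_V)\longrightarrow\chB(\xi)\longrightarrow\chB(U_1,\dots,U_n,V|W).
$$
Adjoining an entry which lies below another entry is an equivalence, and $\chB(\xi)$ is contractible if some $U_i$ equals $W$ \cite[Theorem~B and \S8.3]{KX}.

In \cite[Appendix~D]{KX} the sequence is obtained by applying $\bar W$ to an extension of simplicial groups. The kernel is $D(\xi|_V)$, and the middle term deformation retracts to $D(\xi)$, which conjugates the kernel by the action coming from the crossed structure. Hence $\CF(W)$ maps onto $\pi_1\chB(\xi)$, and its action on the homotopy groups of the fiber is induced by its action on the groups $\CF(U)$ with $U\leq V$.

\item[(F3)] The fundamental group of $\chB(U_0,U_1|W)$ is the quotient of $\CF(W)$ by the images of $\CF(U_0)$ and $\CF(U_1)$. The groups $\pi_2$ and $\pi_3$ are the cokernel and the kernel of
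$$
\CF(U_0\wedge U_1)\longrightarrow\CF(U_0)\times_{\CF(W)}\CF(U_1).
$$
This is the Moore complex computation of \cite[\S7.4]{KX}.

\item[(F4)] The functor $\CF\mapsto\chB_\CF(\xi)$ preserves finite products and filtered colimits. Indeed, by the normal form of \cite[\S6.3]{KX}, each of its sets of simplices is naturally a finite product of groups $\CF(U)$. For finite $G$, the functor $\CF\mapsto[BG,\chB_\CF(\xi)]$ also preserves filtered colimits, because by (F1) one may replace $BG$ by its finite $(n+2)$-skeleton.
\end{enumerate}

\subsection{Cutting a cover}

To \emph{cut} $\xi=(U_1,\dots,U_n|W)$ along a pair $(V_0,V_1)$ is to replace each $U_i$ by the two entries $U_i\wedge V_0$ and $U_i\wedge V_1$. The resulting configuration $\xi'$ refines $\xi$.

\begin{lemma}[Cutting lemma]\label{lem:cut}
Suppose that $\chB(U\wedge V_0,U\wedge V_1|U)$ is contractible whenever $U$ is the meet of a nonempty subfamily of $U_1,\dots,U_n$. Then $\chB(\xi')\to\chB(\xi)$ is an equivalence.
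\end{lemma}

\begin{proof}
Let $\fV$ be any family below $W$ such that $\chB(\fV\wedge U|U)$ is contractible for all these $U$. We claim that
$$
\chB(\fV|W)\longrightarrow\chB(\fV,U_1,\dots,U_n|W)
$$
is an equivalence. We argue by induction on $n$, so only the last step, which adjoins $U_n$, needs attention. By (F2) its fiber is $\chB(\fV\wedge U_n,U_1\wedge U_n,\dots,U_{n-1}\wedge U_n|U_n)$. The induction hypothesis identifies this with $\chB(\fV\wedge U_n|U_n)$, which is contractible.

Now let $\fV$ be the family of $\xi'$. The family $\fV\wedge U$ contains $U\wedge V_0$ and $U\wedge V_1$, and each of its entries lies below one of these two. So the claim applies. The map $\chB(\fV,U_1,\dots,U_n|W)\to\chB(\xi)$ which drops $\fV$ is an equivalence by (F2), and the composite of the two maps is the refinement map.
\end{proof}

\subsection{A nonabelian Shapiro lemma}

Suppose that the semilattice has a top element $X$, and let $G$ be a finite group. Let $\uG$ be the crossed precosheaf with value $G$ at $X$ and trivial value elsewhere. If no entry of $\xi=(U_1,\dots,U_n|X)$ equals $X$, then $\chB_{\uG}(\xi)=BG$. A morphism $\pi\colon\CF\to\uG$ therefore gives a map $\chB_\CF(\xi)\to BG$.

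\begin{definition}\label{def:coinduced}
The crossed precosheaf $\CF$ is \emph{coinduced over $V$} if its restriction to $\{U:U\leq V\}$ is a direct product of crossed subprecosheaves $\CF^h$, $h\in G$, and each $\gamma\in\CF(X)$ carries $\CF^h$ onto $\CF^{\pi(\gamma)h}$.
\end{definition}

\begin{theorem}\label{thm:shapiro}
Suppose that $\CF$ is coinduced over every entry of $\xi$. Let $s\in[BG,\chB_\CF(\xi)]$ project to the class of the identity of $BG$. Then $s=\kappa\circ B\rho$ for a homomorphism $\rho\colon G\to\CF(X)$, which is unique up to conjugacy.
\end{theorem}

\begin{proof}
The set $[BG,B\CF(X)]$ consists of the conjugacy classes of homomorphisms. The map $\kappa$ is a composite of fibrations $F\to E\to E'$ as in (F2), each of which adjoins one entry. It suffices to show that a pointed map $BG\to E'$ inducing the identity on $G$ has a lift to $E$, unique up to homotopy. The lifts are the sections of the pulled-back fibration $F\to T\to BG$.

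By (F4) we have $\pi_kF=\prod_{h\in G}\Pi_k^h$, where $\Pi^h_k$ comes from $\CF^h$. An element of $\pi_1T$ over $g\in G$ acts on $\pi_kF$ through its image in $\pi_1E$. This image is represented by some $\gamma\in\CF(X)$ with $\pi(\gamma)=g$. By (F2), the element therefore carries $\Pi^h_k$ onto $\Pi_k^{gh}$.

Put $N=\pi_1F$ and $\Gamma=\pi_1T$. We first show that $1\to N\to\Gamma\to G\to1$ splits. Let $K=\prod_{h\neq1}\Pi_1^h$. The group $\Gamma$ acts on the principal $N/K$-bundle $\Gamma/K\to G$, which gives a homomorphism $\Gamma\to(N/K)\wr G$ over $G$. On the fiber over $g$, the group $N$ acts through its quotient $\Pi_1^g$, and this quotient acts simply transitively. So $N$ maps bijectively to the base group of the wreath product, and $\Gamma\cong(N/K)\wr G$.

Two splittings differ by a function $z\colon G\to N$ with $z(gh)=z(g)\,{}^gz(h)$. Let $m\in N$ be the element whose $h$-component is that of $z(h)$, for every $h$. Comparing $gh$-components gives $z(g)\,{}^gm=m$. Thus the splittings are conjugate by $m$, and $B\Gamma\to BG$ has a unique section up to homotopy.

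For $k\geq2$, a splitting makes $\pi_kF$ a coinduced $G$-module. The obstructions to lifting the section through the Postnikov tower of $T$ lie in $H^{k+1}(G;\pi_kF)$, and the obstructions to uniqueness lie in $H^k(G;\pi_kF)$. All these groups vanish.
\end{proof}

\section{Stabilized spin systems}\label{sec:stable}

\subsection{Registers and layers}\label{sec:registers}

We give $X$ the $\ell^\infty$-metric and write $S^r$ for the closed $r$-neighborhood of $S$. A \emph{qudit} is a triple $(x,n,i)\in X\times\ZZ_{\geq2}\times\NN$, consisting of a position, a dimension and a label. Let $\CA$ be the algebraic tensor product of the algebras $\mathrm{Mat}_n(\mathbb C)$ over all qudits, and let $\CA(S)$ be the subalgebra of the qudits with position in $S$.

A \emph{register} is a set of qudits with finitely many members in each bounded set. Each register is a spin system in the sense of \cite{KX}, and each spin system arises in this way. The labels leave room for as many disjoint copies as we need. A reader who prefers systems on $\ZZ^d$ may move every qudit to a nearest lattice point.

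Let $\Sigma$ be a register. A QCA of \emph{spread} $r$ is a $*$-automorphism of its algebra which enlarges supports by at most $r$. Regions are closed semilinear cones, with bottom element $\bot=\{0\}$. The group $\CQ_\Sigma(U)$ consists of the QCAs fixing all qudits outside some $U^r$, and $\CC_\Sigma(U)$ of the circuits with all gates in some $U^r$. By \cite[\S10]{KX},
\begin{equation}\label{eq:basic}
\CQ_\Sigma(U\cap V)=\CQ_\Sigma(U)\cap\CQ_\Sigma(V),
\qquad
\CC_\Sigma(U\cup V)=\CC_\Sigma(U)\,\CC_\Sigma(V),
\end{equation}
and every element of $\CQ_\Sigma(\bot)$ is inner.

The crossed precosheaf $\CE_\Sigma$ agrees with $\CC_\Sigma$, except that $\CE_\Sigma(\bot)$ is the group of local unitaries. Its pairings are commutators, except for those with values in $\CE_\Sigma(\bot)$. These are computed by deleting all distant gates from the two circuits and taking the commutator of the resulting unitaries \cite[\S10.6]{KX}.

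Extension by the identity preserves all this structure. We define $\CQ_\infty$, $\CC_\infty$ and $\CE_\infty$ as the directed unions over all registers. They again satisfy \eqref{eq:basic}.

It is convenient to allow overlapping gates in one layer. An \emph{$r$-gate anchored at $x\in\ZZ^d$} is a unitary in $\CA(\{x\}^r)$. An \emph{$r$-layer} is a family of pairwise commuting $r$-gates, one for each $x\in\ZZ^d$. It is \emph{anchored in $S$} if its gates with $x\notin S$ equal $1$. Sorting the anchors by their residues modulo a large integer shows that a layer defines a finite-depth circuit. Conversely, every circuit is a product of layers.

\begin{lemma}[Swindle with uniform bounds]\label{lem:swindle}
Let $c\subseteq X$ be closed and convex. Assume that $c$ is bounded, or that there are a unit vector $v$ with $c+v\subseteq c$ and a linear form which is positive on $v$ and bounded below on $c$. Let $\beta\in\CQ_\infty(X)$ have spread $r$ and fix all qudits outside $c^r$. Then $\beta$ is a product of five $(r+2)$-layers anchored in $c^{r+2}$.
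\end{lemma}

\begin{proof}
Since $\beta$ preserves the commutant of the qudits which it fixes, it is a QCA of a register $\Sigma_0$ contained in $c^r$. In the second case put $f_n(x)=x+nv$ for $n\geq0$. In the bounded case choose $x_0\in c$ and an integer $m>\operatorname{diam}c^r$, and put $f_n(x)=x+\frac nm(x_0-x)$ for $0\leq n\leq m$. These are $1$-Lipschitz self-maps of $c^r$, and consecutive ones differ by at most $1$.

Choose disjoint copies $\Sigma_n$ of $\Sigma_0$, placing the copy of a qudit at $x$ at the point $f_n(x)$. Their union is a register. Let $\beta_n$ be the copy of $\beta$ on $\Sigma_n$; it has spread $r$. Let $\tau_n$ swap the corresponding qudits of $\Sigma_n$ and $\Sigma_{n+1}$. Then
\begin{equation}\label{eq:swap}
\beta_n\beta_{n+1}^{-1}=(\beta_n\tau_n\beta_n^{-1})\,\tau_n .
\end{equation}
Both factors on the right are $(r+2)$-layers. Their gates are the swaps and the images of the swaps under $\beta_n$, grouped by nearest lattice point.

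For even $n$ the automorphisms \eqref{eq:swap} act on disjoint registers, so their product consists of two layers. The same holds for odd $n$. The product over all $n$ telescopes to $\beta$ in the unbounded case and to $\beta\beta_m^{-1}$ in the bounded case. Finally, $\beta_m$ acts on finitely many qudits at $x_0$, so it is a single gate.
\end{proof}

A convex polyhedral cone $C$ which is not a linear subspace satisfies the hypothesis: choose $v\in C$ with $-v\notin C$, and separate $-v$ from $C$. For such a cone,
\begin{equation}\label{eq:flasque}
\CQ_\infty(C)=\CC_\infty(C).
\end{equation}

\subsection{Essential constancy and homotopy groups}\label{sec:protype}

In this subsection $\chB$, $\CC$ and $\CQ$ stand for $\chB_{\CE_\infty}$, $\CC_\infty$ and $\CQ_\infty$.

\begin{lemma}\label{lem:hyperplane}
Let a linear hyperplane divide a convex polyhedral cone $C$ into closed parts $C_+$ and $C_-$, and put $C_0=C_+\cap C_-$. If $C$ contains no line, or if $C_0$ is not a linear subspace, then $\chB(C_+,C_-|C)$ is contractible.
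\end{lemma}

\begin{proof}
By (F2) we may assume that $C$ has points strictly on both sides. If $C$ contains no line, the segment between two such points misses the origin, so $C_0$ is not a subspace. In both cases, therefore, $C_0\neq\bot$, and \eqref{eq:basic} and \eqref{eq:flasque} give
$$
\CC(C_+)\cap\CC(C_-)=\CC(C_0),\qquad\CC(C_+)\,\CC(C_-)=\CC(C).
$$
Now apply (F3).
\end{proof}

\begin{proof}[Proof of Theorem~A]
Cut $\fO$ successively along the two sides of finitely many linear hyperplanes. All cones which occur lie in orthants, so each cut is an equivalence by Lemmas~\ref{lem:cut} and~\ref{lem:hyperplane}. These covers are cofinal: to refine a given cover, use all hyperplanes which appear in the description of its members. Hence the pro-type is isomorphic to the constant one with value $\CB_d$, compatibly with $\kappa$.

For $1\leq k\leq d$ let $X_k=\RR^k\times0$, let $\fO_k$ be its cover by orthants, and put $Y_k=\chB(\fO_k|X_k)$. Qudits at bounded distance from $X_k$ can be swapped onto $X_k$, so $\CQ(X_k)/\CC(X_k)=\QCA_k$. By (F3) and \eqref{eq:basic}, $Y_1\simeq K(U(1),3)$.

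Let $k\geq2$, and assume that $Y_{k-1}$ is simply connected. Let $H_\pm=X_k\cap\{\pm x_k\geq0\}$, and let $\fO_\pm$ be the families of orthants in these halves. They are obtained from the one-entry families $(H_\pm)$ by cutting along $x_1=0,\dots,x_{k-1}=0$. Every cone $C_0$ arising in the process contains exactly one half of the $k$th axis. Lemmas~\ref{lem:cut} and~\ref{lem:hyperplane} therefore give
$$
\chB(\fO_+|H_+)\simeq *,\qquad
\chB(\fO_-|X_k)\simeq\chB(H_-|X_k)\simeq B\bigl(\CC(X_k)/\CC(H_-)\bigr).
$$
By the first formula and (F2), adjoining $H_+$ to $\fO_k$ is an equivalence. Dropping $\fO_+$ then gives $Y_k\simeq\chB(\fO_-,H_+|X_k)$.

Put $Z=\chB(\fO_{k-1}|H_+)$. Adjoining $H_+$ to $\fO_-$, and adjoining $X_{k-1}$ to $\fO_{k-1}$, we obtain fibration sequences
$$
Z\longrightarrow B\bigl(\CC(X_k)/\CC(H_-)\bigr)\longrightarrow Y_k,
\qquad
Y_{k-1}\longrightarrow Z\longrightarrow B\bigl(\CC(H_+)/\CC(X_{k-1})\bigr).
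$$
The second shows that $\pi_1Z=\CC(H_+)/\CC(X_{k-1})$ and that $\pi_jZ=\pi_jY_{k-1}$ for $j\geq2$. In the first, the map on $\pi_1Z$ is induced by inclusion, by naturality of $\kappa$. By \eqref{eq:basic} and \eqref{eq:flasque} it is onto, with kernel
$$
\bigl(\CC(H_+)\cap\CC(H_-)\bigr)/\CC(X_{k-1})=\CQ(X_{k-1})/\CC(X_{k-1})=\QCA_{k-1}.
$$
Thus $\pi_1Y_k=0$, $\pi_2Y_k=\QCA_{k-1}$, and $\pi_{j+1}Y_k=\pi_jY_{k-1}$ for $j\geq2$. Since $Y_d=\CB_d$, the theorem follows by induction.
\end{proof}

\section{The crossed precosheaf of controlled circuits}\label{sec:controlled}

Fix a nontrivial finite group $G$ and a register $\Sigma$.

\subsection{Regions at a large scale}

Consider the following subsets of $\RR$:
$$
J_+=[0,\infty),\qquad J_-=(-\infty,0],\qquad
I_0=\bigcup_{k\in\ZZ}[2k,2k+1],\qquad I_1=\bigcup_{k\in\ZZ}[2k-1,2k].
$$
Let $\mathsf O$ be the semilattice generated under intersection by $X$ and the half-spaces $\{x_j\in J_\pm\}$. Let $\mathsf M$ be generated by $\mathsf O$ and the sets $\{x_j\in I_i\}$.

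The connected components of a region $U\in\mathsf M$ are products of points, unit intervals, half-lines and lines, and distinct components are at distance at least $1$. Either all of them are bounded, in which case we call $U$ \emph{granular}, or none is. The only granular member of $\mathsf O$ is $\bot$.

Let $\fW$ be the cover obtained by cutting $\fO$ along the pairs $(\{x_j\in I_0\},\{x_j\in I_1\})$ for $j=1,\dots,d$. Each member of $\fW$ lies in one of the sets $I_{i_1}\times\dots\times I_{i_d}$, whose components are unit cubes.

We dilate all regions by an integer $R$ and write $U[r]=(RU)^r$, and likewise for components and cubes. Working one coordinate at a time, one finds
\begin{equation}\label{eq:thick}
U[r]\cap V[r]=(U\cap V)[r]\qquad(U,V\in\mathsf M,\ R>2r).
\end{equation}
\emph{In this section all radii are independent of $R$, and all identities are meant for sufficiently large $R$.}

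\subsection{Controlled circuits}

At each point of $\frac12\ZZ^d$ reserve one qudit $\mathbb C[G]$ which is not in $\Sigma$. Let $\CA'$ be the algebra of the unreserved qudits. Lemma~\ref{lem:swindle} remains valid within $\CA'$.

At scale $R$, assign to each unit cube $b$ the reserved qudit at the center of $Rb$, and let $p^h_b$ be its projection onto the basis vector $h\in G$. The action $\lambda_R$ lives on these qudits and satisfies $\lambda_R(g)(p_b^h)=p_b^{gh}$. Let $\mathcal D$ be the commutative algebra generated by the $p^h_b$.

A \emph{controlled $r$-gate} anchored at $x$ is a unitary in the algebra generated by $\CA'(\{x\}^r)$ and the $p^h_b$ with $x\in b[r]$. It is \emph{uncontrolled} if it lies in $\CA'$. Controlled $r$-layers are defined as before. A sequence of controlled $r$-layers, one for each $R$ and all with the same $r$, defines a function
$$
(R,S)\longmapsto\text{the product of the gates at scale $R$ which are anchored in $S$},
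$$
where $S$ ranges over the bounded subsets of $X$.

\begin{definition}
Let $\CP$ be the group generated by these functions under pointwise multiplication, where functions which agree for large $R$ are identified. For $U\in\mathsf M$, let $\CP(U)$ be the subgroup generated by the sequences of layers anchored in some $U[r]$.
\end{definition}

We write $A(S)$ for the value of $A\in\CP$, suppressing $R$. It is obtained from a word for $A$ by deleting the gates anchored outside $S$. Consequently, $A\in\CP(U)$ if and only if there is an $r$ such that $A(S)=A(S\cap U[r])$ for all $S$. At each scale the limit $\Ad A=\lim_S\Ad_{A(S)}$ is an element of $\CC_\infty(X)$, whose gates have diameter of order $R$.

Let $U$ be granular and $A\in\CP(U)$. For a component $c$ of $U$ put $A_c=A(c[r])$, with $r$ large. These unitaries do not depend on $r$, they commute with each other, and $\Ad A=\prod_c\Ad_{A_c}$. Define
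$$
\CN(U)=
\begin{cases}
\{A\in\CP(U):A_c=1\text{ for all }c\},&U\text{ granular},\\
\{A\in\CP(U):\Ad A=\id\},&\text{otherwise.}
\end{cases}
$$
These subgroups increase with $U$, and all their elements satisfy $\Ad A=\id$.

\begin{lemma}\label{lem:commutators}
For $U,V\in\mathsf M$ we have
$$
[\CP(U),\CP(V)]\subseteq\CP(U\cap V),\qquad[\CN(U),\CP(V)]\subseteq\CN(U\cap V).
$$
\end{lemma}

\begin{proof}
The algebra $\mathcal D$ commutes with all controlled gates. So conjugation of $y\in\CA'(T)\otimes\mathcal D$ by a controlled $r$-layer involves only the gates anchored in $T^r$, and gives an element of $\CA'(T^{2r})\otimes\mathcal D$. By iteration, each $A\in\CP$ has a radius $t$ such that $A(S)\,y\,A(S)^{-1}$ depends only on $S\cap T^t$, and equals $(\Ad A)(y)$ if $S\supseteq T^t$.

Let $A\in\CP(U)$ and $A'\in\CP(V)$, and take $y=A'(S')$. We find a radius $s$ such that $[A(S),A'(S')]$ depends on $S$ only through its intersection with $U[s]\cap V[s]=(U\cap V)[s]$. By symmetry the same is true of $S'$. Setting $S=S'$ proves the first inclusion.

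The second inclusion is clear unless $U\cap V$ is granular. In that case let $c$ be a component, let $r\geq s$, and take $r'$ much larger than $r$. The sets $c[r]$ and $c[r']$ have the same intersection with $(U\cap V)[s]$. With $y=A'(c[r])$ we get
\begin{equation}\label{eq:commutator}
[A,A']_c=[A(c[r']),y]=(\Ad A)(y)\,y^{-1}.
\end{equation}
This equals $1$ if $A\in\CN(U)$.
\end{proof}

The group $G$ acts on $\CP$ by applying $\lambda_R$ to every gate. It preserves all $\CP(U)$ and $\CN(U)$. Put
$$
\CF(U)=\CP(U)/\CN(U)\quad(U\neq X),\qquad\CF(X)=\bigl(\CP/\CN(X)\bigr)\rtimes G.
$$
By the first inclusion of Lemma~\ref{lem:commutators}, the groups $\CP(U)$, with $\CP\rtimes G$ at the top, form a crossed precosheaf of subgroups. By the second, the $\CN(U)$ are normal and the commutator pairings descend to the quotients. Thus $\CF$ is a crossed precosheaf on $\mathsf M$.

Let $\CF_0\subseteq\CF$ be the crossed subprecosheaf represented by words in uncontrolled layers. Since $G$ acts trivially on it, there are morphisms
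$$
\CF_0\times\uG\longrightarrow\CF\xrightarrow{\ \pi\ }\uG .
$$
After restriction to $\mathsf O$ there are also morphisms
$$
\Delta\colon\CE_\Sigma\longrightarrow\CF_0,
\qquad
\ev\colon\CF\longrightarrow\varinjlim_{R_0}\prod_{R\geq R_0}\CE_\infty .
$$
The first sends a circuit, or a local unitary regarded as one gate, to the constant sequence. The second sends $A$ to $\Ad A$ on unbounded regions and to $A_{\{0\}}$ at $\bot$, and it sends $g\in G$ to $\lambda_R(g)$. Both preserve the pairings with values at $\bot$. Indeed, on either side such a pairing is the commutator of two truncated words, and the argument of Lemma~\ref{lem:commutators} shows that it does not matter which distant gates are deleted.

\subsection{From cones to cubes}

\begin{proposition}\label{prop:cubes}
The refinement map $\chB_{\CF_0}(\fW|X)\to\chB_{\CF_0}(\fO|X)$ is an equivalence.
\end{proposition}

\begin{proof}
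We apply Lemma~\ref{lem:cut} to the cut in direction $j$. Let $U$ be an intersection of members of the preceding cover. It is a product region contained in an orthant, and its $j$th factor is $\{0\}$, $J_+$ or $J_-$. Put $U_i=U\cap\{x_j\in I_i\}$ and $U_{01}=U_0\cap U_1$. We must show that $\chB_{\CF_0}(U_0,U_1|U)$ is contractible. If the $j$th factor is $\{0\}$, then $U_0=U$ and (F2) applies. So assume that it is a half-line. Then $U$ is not granular, and we use (F3).

A layer anchored in $U[r]$ is the product of one anchored in $U_0[r]$ and one anchored in $U_1[r]$. Hence the fundamental group is trivial.

Suppose that $a_0\in\CF_0(U_0)$ and $a_1\in\CF_0(U_1)$ have the same image in $\CF_0(U)$, and put $\beta=\Ad a_0=\Ad a_1$. By \eqref{eq:thick} there is an $r$ such that $\beta$ has spread $r$ and fixes all qudits outside $U_{01}[r]$. For large $R$ it is therefore a product of QCAs supported on the sets $c[r]$, where $c$ runs over the components of $U_{01}$. Each $Rc$ satisfies the hypothesis of Lemma~\ref{lem:swindle}, and the bounds in that lemma depend on neither $c$ nor $R$. Thus $\beta=\Ad a$ for some $a\in\CF_0(U_{01})$.

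Let $Z(V)$ be the kernel of $\Ad$ on $\CF_0(V)$. It remains to show that
$$
Z(U_{01})\longrightarrow Z(U_0)\times Z(U_1)
$$
is bijective. Either all three regions are granular or none is, and in the latter case the groups are trivial. For granular $V$, the group $Z(V)$ consists, at each scale, of all families of phases indexed by the components of $V$. Fix a component of the product of the factors of $U$ other than the $j$th. Over it, the components of $U_{01}$ are the integer points of the half-line. Those of $U_0$ and $U_1$ together are its endpoint and its unit intervals. The map is then
$$
(z_0,z_1,z_2,\dots)\longmapsto(z_0,\ z_0z_1,\ z_1z_2,\ \dots),
$$
which is bijective.
\end{proof}

\begin{proposition}\label{prop:coinduced}
The crossed precosheaf $\CF$ is coinduced over every member of $\fW$.
\end{proposition}

\begin{proof}
It suffices to treat $V=I_{i_1}\times\dots\times I_{i_d}$. Let $A\in\CP(V)$ be given by a word anchored in $V[r]$, and let $h\in G$. For each component $b$ of $V$, replace every gate $u$ anchored in $b[r]$ by $up^h_b+1-p_b^h$, and call the result $e_hA$. This replacement is multiplicative, so
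$$
(e_hA)(S)=\prod_b\bigl(A(S\cap b[r])\,p_b^h+1-p_b^h\bigr).
$$
Hence $e_h$ is a well-defined endomorphism of $\CP(V)$, and it preserves $\CP(U)$ and $\CN(U)$ for all $U\subseteq V$.

For each $b$ the projections $p^h_b$ are orthogonal and sum to $1$. Therefore the $e_h$ are idempotent, $e_he_k$ is trivial for $h\neq k$, their images commute, and $\prod_he_hA=A$. So below $V$ the crossed precosheaf $\CF$ is the direct product of the $\CF^h=e_h\CF$. Conjugation by $\CP$ commutes with $e_h$, because all gates commute with the $p_b^h$. An element $g\in G$ carries $\CF^h$ onto $\CF^{gh}$.
\end{proof}

\section{Classification of finite symmetries}\label{sec:finite}

\subsection{Actions by circuits}\label{sec:classification}

We abbreviate $\chB_{\CE_\Sigma}(\fO|X)$ to $\chB_\Sigma$.

\begin{lemma}\label{lem:stack}
Let $\sigma$ be an on-site action on a register $\Sigma'$ disjoint from $\Sigma$. Consider the morphism $\CE_\Sigma\times\uG\to\CE_\infty$ given by the inclusion and by $\sigma$. The induced map $\chB_\Sigma\times BG\to\CB_d$ is homotopic to the first projection followed by the canonical map $\chB_\Sigma\to\CB_d$.
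\end{lemma}

\begin{proof}
The morphism factors through the tensor product $\CE_\Sigma\times\CE_{\Sigma'}\to\CE_\infty$. The map $BG\to\chB_{\Sigma'}$ on the second factor is the anomaly of $\sigma$, which is null-homotopic by \cite[\S10.7]{KX}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Conjugation does not change the free homotopy class of $B\rho$. Together with Lemma~\ref{lem:stack}, this shows that stably equivalent actions have the same stable anomaly.

For a register $\Sigma$, Section~\ref{sec:controlled} and (F4) provide maps
$$
\chB_\Sigma\times BG\xrightarrow{\ \Delta\ }
\chB_{\CF_0}(\fO|X)\times BG\xleftarrow{\ \simeq\ }
\chB_{\CF_0}(\fW|X)\times BG\longrightarrow\chB_\CF(\fW|X),
$$
where the equivalence is that of Proposition~\ref{prop:cubes}. For $a\in[BG,\chB_\Sigma]$, let $s(a)$ be the image of $(a,\id)$ in $[BG,\chB_\CF(\fW|X)]$. By Proposition~\ref{prop:coinduced} and Theorem~\ref{thm:shapiro}, $s(a)$ is the anomaly of a homomorphism $\rho_a\colon G\to\CF(X)$, unique up to conjugacy.

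\emph{Injectivity.} Suppose that $\alpha(\rho_0)=\alpha(\rho_1)$. By (F4) there is a register $\Sigma$ which carries both actions and on which they have the same anomaly $a\in[BG,\chB_\Sigma]$. All the maps above commute with $\kappa$. So both homomorphisms $g\mapsto(\Delta\rho_i(g),g)$ have anomaly $s(a)$ at $\fW$, and they are conjugate in $\CF(X)$. Apply $\ev$ to a conjugating element. Since $G$ is finite, for every large $R$ we obtain $W_R\in\CC_\infty(X)$ such that
$$
W_R\,\bigl(\rho_0(g)\otimes\lambda_R(g)\bigr)\,W_R^{-1}=\rho_1(g)\otimes\lambda_R(g)
\qquad\text{for all }g\in G.
$$

\emph{Surjectivity.} By (F4), a given class in $[BG,\CB_d]$ comes from some $a\in[BG,\chB_\Sigma]$. By naturality of the refinement map, the anomaly of $\rho_a$ at $\fO$ is the image of $(a,\id)$ in $[BG,\chB_\CF(\fO|X)]$. Apply $\ev$ to this equality. The homomorphism $\ev\circ\rho_a$ is defined at some stage $R_0$ of the colimit, and by (F4) the equality holds at a later stage. Now project to one factor with $R$ large. This gives an action $G\to\CC_\infty(X)$ whose stable anomaly is the image of $(a,\id)$ under the map of Lemma~\ref{lem:stack} for $\sigma=\lambda_R$. By that lemma, it is the given class.
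\end{proof}

Recall that a gauging of $(\CE_\Sigma,\rho)$ is an extension of $\rho$ to a morphism from a gauge precosheaf to $\CE_\Sigma$ \cite[\S9.1]{KX}.

\begin{corollary}[Converse to the gauging theorem]\label{cor:converse}
For an action $\rho$ of a finite group by circuits, the following are equivalent.
\begin{enumerate}
\item The stable anomaly $\alpha(\rho)$ is trivial.
\item For some on-site $\sigma$, the action $\rho\otimes\sigma$ is conjugate by a circuit to an on-site action.
\item For some on-site $\sigma$, the action $\rho\otimes\sigma$ admits a gauging.
\item For some on-site $\sigma$, the anomaly of $\rho\otimes\sigma$ is trivial at every finite cover.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~B with $\rho_1$ trivial gives $(1)\Rightarrow(2)$. Here $\sigma$ is $\lambda_R$, extended trivially to the other qudits used by the circuit. The implications $(2)\Rightarrow(3)\Rightarrow(4)$ are in \cite[\S10.7 and Theorem~D]{KX}. Lemma~\ref{lem:stack} gives $(4)\Rightarrow(1)$.
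\end{proof}

The action $\lambda_R$ fixes a product state. This proves the statement about invariant states made in the Introduction.

\subsection{Actions by quantum cellular automata}\label{sec:qca}

Let $\widehat\CE_\Sigma$ be obtained from the restriction of $\CE_\Sigma$ to $\mathsf O$ by enlarging the top group to $\CQ_\Sigma(X)$. A QCA $\gamma$ pairs with an automorphism by the commutator, and with a local unitary $u$ by $\gamma(u)u^{-1}$. The proof below shows that this is a crossed precosheaf. Let $\widehat\CE_\infty$ be the union over all registers, and put $\widehat\CB_d=\chB_{\widehat\CE_\infty}(\fO|X)$.

\begin{theorem}\label{thm:qca}
There is a fibration sequence $\CB_d\to\widehat\CB_d\to B\,\QCA_d$. For finite $G$, the anomaly is a bijection from the stable equivalence classes of actions $G\to\CQ_\infty(X)$ to $[BG,\widehat\CB_d]$.
\end{theorem}

\begin{proof}
The group $\Gamma=\CQ_\Sigma(X)$ acts on $\CP$ gate by gate. It commutes with $G$ and preserves $\CP(U)$, $\CN(U)$ and the uncontrolled layers. Extend $\Ad$ to $\CP^+=\CP\rtimes(\Gamma\times G)$ by $\Ad(A,\gamma,g)=\Ad A\circ\gamma\circ\lambda_R(g)$. Let $\CN^+$ consist of the elements of its kernel with $g=1$.

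For $\zeta\in\CP^+$ and $A\in\CP(V)$ with $V$ granular, \eqref{eq:commutator} gives $(\zeta A\zeta^{-1})_c=(\Ad\zeta)(A_c)$. Hence $[\CN^+,\CP(V)]\subseteq\CN(V)$, and for other $V$ this inclusion is clear. We may therefore replace $\CF(X)$ by $\CP^+/\CN^+$, and $\CF_0(X)$ by its product with $\Gamma$. The results are again crossed precosheaves. The constant sequences embed $\widehat\CE_\Sigma$ in the new $\CF_0$, so $\widehat\CE_\Sigma$ is a crossed precosheaf too. By the normal form in (F4), the simplicial group of $\widehat\CE_\infty$ is an extension of the constant group $\QCA_d$ by that of $\CE_\infty$. This gives the fibration.

The proof of Proposition~\ref{prop:cubes} does not involve the top group. Proposition~\ref{prop:coinduced} remains true because $\Gamma$ fixes the $p_b^h$. The proof of Theorem~B now applies verbatim, except that the conjugating element $W_R$ is a QCA. Tensor it with a copy of $W_R^{-1}$ on a new register, on which $G$ acts trivially. By \eqref{eq:swap} the result is a circuit.
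\end{proof}

Ji and Yang \cite{JY,JY2} form the colimit $\CQ^*(\ZZ^d)$ of the QCA groups of all spin systems on $\ZZ^d$, along Kronecker products. Their space of QCAs is based on the plus construction $B\CQ^*(\ZZ^d)^+$ with respect to the perfect subgroup of circuits. They show that if an action of a finite group is stably on-site, then its map to this space is null-homotopic. The converse also holds.

\begin{corollary}\label{cor:JY}
Let a finite group $G$ act by QCAs on a spin system on $\ZZ^d$. If the induced map $BG\to B\CQ^*(\ZZ^d)^+$ is null-homotopic, then the action is stably equivalent to an on-site action.
\end{corollary}

\begin{proof}
Take the colimit of the crossed precosheaves $\widehat\CE$ along the same Kronecker products. By (F2) and \eqref{eq:basic}, its canonical map $\kappa$ at $\fO$ kills all circuits in the fundamental group. So $\kappa$ factors through the plus construction, and the anomaly vanishes in the colimit. By (F4) it vanishes after adding one register of ancillas, and Theorem~\ref{thm:qca} applies.
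\end{proof}

\subsection{One and two spatial dimensions}\label{sec:lowdim}

\begin{proof}[Proof of Theorem~C]
Repeat Section~\ref{sec:controlled} and the proof of injectivity in Theorem~B, taking for $\CA'$ the algebra of $\Sigma$ itself. Other unreserved qudits were needed only once, when Lemma~\ref{lem:swindle} was applied to the components $c$ of $U_{01}$ in Proposition~\ref{prop:cubes}.

For $d\leq2$ such a component is a point, a segment or a half-line. Group the qudits in $c[r]$ into consecutive blocks of length $r$. A QCA of spread $r$ supported on $c[r]$ becomes a nearest-neighbor QCA of a chain, and its index is $1$ because the chain has an end. By \cite{GNVW}, a nearest-neighbor QCA of index $1$ is a product of two layers of gates on pairs of adjacent sites. The size of these gates depends only on $r$, which is what the proof requires.

For the last assertion, Theorem~A shows that $\CB_2$ has $\pi_2=\QQ^\times_{>0}$, $\pi_4=U(1)$, and no other homotopy groups. Since $\QQ^\times_{>0}$ is free abelian, the homology of $K(\QQ^\times_{>0},2)$ is concentrated in even degrees. So $H^5(K(\QQ^\times_{>0},2);U(1))=0$, and $\CB_2\simeq K(\QQ^\times_{>0},2)\times K(U(1),4)$. Now apply Theorem~B.
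\end{proof}

In particular, by Theorem~H of \cite{KX}, a finite symmetry in the plane with $o_2=0$ and $o_4=0$ can be made on-site with one ancilla of dimension $|G|$ in each $R\times R$ square.

\section{The uniform lattice in three or more dimensions}\label{sec:uniform}

We now prove Theorem~D. No ancillas are used in this section, and we write $\CC$ for $\CC_\Sigma$.

Some member $U$ of the cover $\fU$ contains a nonempty open convex cone. In this cone choose integer vectors $v_1,\dots,v_{d-1}$ which span a hyperplane $P$, and integer vectors $w_+$ and $w_-$ strictly on opposite sides of $P$. Let $H_\pm$ be the corresponding closed half-spaces. We use the coordinates $(n_1,\dots,n_{d-1},k)$ with respect to the basis $v_1,\dots,v_{d-1},w_+$, and the associated maximum norm.

Let $\theta$ be the permutation of $\ZZ_{\geq0}^{d-1}$ which increases $n_1$ by one if $n_1\geq n_2$, and decreases $n_2$ by one otherwise. Its orbits are nested V-shaped chains. For an integer $k\geq0$, let $s_k$ be the QCA which permutes the sites of $\Lambda_k=\ZZ_{\geq0}^{d-1}\times\{k\}$ by $\theta$ and fixes all other sites.

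\begin{lemma}\label{lem:flux}
If $d\geq3$, then $s_0\notin\CC(P)$.
\end{lemma}

\begin{proof}
Suppose that $s_0$ is a circuit with gates in a slab $|k|\leq r$. Let $T$ be the set of sites in this slab with all $|n_i|\leq L$. Deleting the gates not contained in $T$ gives an automorphism $\beta$ of the algebra of $T$. There is a radius $t$, independent of $L$, such that $\beta$ has spread $t$ and agrees with $s_0$ on the sites of $T$ with all $|n_i|\leq L-t$. Call these sites \emph{inner}.

Let $T_+$ be the set of sites of $T$ with $n_1\geq n_2$. Let $E\subseteq T_+$ consist of those which are not inner and have $n_1-n_2\leq2t$. Let $F$ be the set of inner sites of $\Lambda_0$ with $n_2=n_1+1$; it is disjoint from $T_+$.

Then $\beta$ maps the algebra of $(T_+\setminus E)\cup F$ into the algebra of $T_+$. For inner sites this follows from the definition of $s_0$, and for the others from the bound on the spread. Comparing dimensions gives $|F|\leq|E|$. But $|F|$ has order $L^{d-2}$, whereas $|E|=O(L^{d-3})$.
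\end{proof}

\begin{proof}[Proof of Theorem~D]
Let $\tau_{k,l}$ swap $\Lambda_k$ with $\Lambda_l$. As in \eqref{eq:swap}, $s_ks_{k+1}^{-1}$ consists of two layers of swaps. Moreover,
$$
[s_ks_{k+1}^{-1},\tau_{k,k+2}]=s_ks_{k+2}^{-1}.
$$
For $j=0,2$, take products over all $k\geq0$ with $k\equiv j\pmod4$ and put
$$
x_j=\prod_ks_ks_{k+1}^{-1},\qquad y_j=\prod_k\tau_{k,k+2}.
$$
These circuits lie in $\CC(U\cap H_+)$, and $[x_0,y_0][x_2,y_2]$ telescopes to $s_0$. The same construction with $w_-$ gives $x'_j,y'_j\in\CC(U\cap H_-)$. Thus
\begin{equation}\label{eq:surface}
[x_0,y_0][x_2,y_2]=s_0=[x'_0,y'_0][x'_2,y'_2].
\end{equation}
This defines a homomorphism $\rho$ from the genus-four surface group $G$ to $\CC(U)$.

The anomaly of $\rho$ at $\fU$ factors through $B\CC(U)\to B\CC(X)\to\chB(U|X)$, which is null-homotopic by (F2). Suppose that its anomaly at $(H_-,H_+)$ is also trivial. By (F2) there is a fibration sequence
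$$
B\bigl(\CC(H_+)/\CC(P)\bigr)\longrightarrow B\bigl(\CC(X)/\CC(H_-)\bigr)\longrightarrow\chB(H_-,H_+|X).
$$
So $G\to\CC(X)/\CC(H_-)$ lifts to a homomorphism $G\to\CC(H_+)/\CC(P)$. The kernel of the map between these two quotients is central, because $[\CC(H_+),\CC(H_-)]\subseteq\CC(P)$. The lift therefore sends the primed generators to central elements, and the unprimed ones to central multiples of $x_j$ and $y_j$. Relation \eqref{eq:surface} now gives $s_0\in\CC(P)$, contrary to Lemma~\ref{lem:flux}.

If the pro-type were essentially constant, a single cover would detect the anomalies of all actions \cite[\S9.2]{KX}. We have shown that no cover does.
\end{proof}

\end{document}
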